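\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\vol}{vol}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\FF}{\mathcal{F}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{result}{Result}[section]
\newtheorem{lem}[result]{Lemma}
\newtheorem{prp}[result]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[result]{Remark}
\newtheorem*{defn}{Definition}

\title{Trimmed balls and the chromatic number of Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We color $\R^n$ with $O(n\log n\cdot (3\sqrt3/2)^n)$ colors so that points at distance $1$ never share a color. The base $3\sqrt3/2\approx 2.5981$ is smaller than the base $3$ of Larman and Rogers, and smaller than the base $2^{3/2}$ which they suggested might be the truth. We obtain the same base in a stronger Euclidean Ramsey problem, improving bounds of Conlon and Fox and of Currier, Mody, Xie and Zhang. The saving is the probability that a Euclidean ball is closed under addition, which Hunter recently exploited for the triangle removal lemma.
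\end{abstract}

\section{Introduction}

We begin with the high-dimensional form of the Hadwiger--Nelson problem.

\begin{defn}
The \textit{chromatic number} $\chi(\R^n)$ is the least number of colors needed to color $\R^n$ so that any two points at distance $1$ receive different colors.
\end{defn}

Frankl and Wilson \cite{FW} proved that $\chi(\R^n)$ grows exponentially, and Raigorodskii \cite{raigorodskii} sharpened their bound to $(1.239+o(1))^n$. In the other direction, Larman and Rogers \cite{LR} showed in 1972 that
\begin{equation}\label{LR bound}
\chi(\R^n)\le (3+o(1))^n,
\end{equation}
and they suggested that the correct base might be $2^{3/2}\approx 2.828$ (see \cite[Problem 704]{bloom}). Prosanov \cite{prosanov} gave a second proof of Eq.~\ref{LR bound}. This bound stood for more than fifty years; see Remark~\ref{credit} regarding a recent announcement.

There is a more demanding problem, which goes back to Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{EGMRSS}. Let $\ell_m$ denote $m$ collinear points with consecutive distances equal to $1$.

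\begin{defn}
For $K\subset\R^n$, we write $\R^n\not\to(\ell_2,K)$ if some red/blue coloring of $\R^n$ has no two red points at distance $1$ and no blue congruent copy of $K$. We call $K$ \textit{$1$-separated} if its distinct points are at distance at least $1$.
\end{defn}

Conlon and Fox \cite{CF} proved that $\R^n\not\to(\ell_2,K)$ whenever $R>2$ and $K$ is a $1$-separated set of diameter at most $R-1$ with
\begin{equation}\label{CF bound}
|K|>10^{4n}\log_2R.
\end{equation}
Currier, Mody, Xie and Zhang \cite{CMXZ} recently reduced the base considerably, using colorings built from lattices.\footnote{We recall their base as $5$ for lines, and as larger for general $K$. Nothing below depends on these figures.} By an observation of Szlam \cite{szlam}, recalled as Lemma~\ref{szlam} below, $\R^n\not\to(\ell_2,K)$ implies $\chi(\R^n)\le|K|$. So any base achieved in Eq.~\ref{CF bound} is also achieved in Eq.~\ref{LR bound}.

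In this note we obtain the base $3\sqrt3/2\approx2.5981$ for both problems.\footnote{Our asymptotic notation is explained in Subsection~\ref{notation}.}

\begin{thm}\label{chromatic}
We have
\[\chi(\R^n)\ll n\log n\left(\frac{3\sqrt3}{2}\right)^n,\]
and the color classes may be taken to be Borel. Moreover, there is a periodic open subset of $\R^n$ with density $\gg(3\sqrt3/2)^{-n}$ which contains no two points at distance $1$.
\end{thm}

\noindent In particular, the growth rate suggested by Larman and Rogers is not the true one.

\begin{thm}\label{ramsey}
There is an absolute constant $C$ such that the following holds for all large $n$ and all $R\ge2$. If $K\subset\R^n$ is $1$-separated, has diameter at most $R$, and satisfies
\[|K|\ge Cn^2\log(nR)\left(\frac{3\sqrt3}{2}\right)^n,\]
then $\R^n\not\to(\ell_2,K)$. Consequently $\R^n\not\to(\ell_2,\ell_m)$ for some $m\ll n^3(3\sqrt3/2)^n$.
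\end{thm}

The factor we save also appears in Hunter's construction for the triangle removal lemma \cite{hunter}. He worked with a Euclidean ball $B\subset \R^n$ centered at the origin, and used that $x+y\in B$ with probability $n^{O(1)}(3/4)^{n/2}$ for random $x,y\in B$. This is essentially the measure of a spherical cap of angular radius $60^\circ$.

Here the same quantity measures the cost of separating two balls. Let $B$ have diameter $1$, and take two translates of $B$ whose centers are at distance $1+\|u\|$. To leave a gap of width $1$ between them, it suffices to remove a total volume of
\[\vol(B)\cdot\P_{x\sim B}(x+u\in B).\]
The base $3$ arises from centers at distance about $3/2$, and for these $\|u\|$ is the radius of $B$. Charging such a neighbor only its true cost turns $3^n$ into
\[3^n\cdot(3/4)^{n/2}=(3\sqrt3/2)^n.\]

For Theorem~\ref{ramsey} there is a further difficulty. Exponentially many points of $K$ may lie close to a single center, so their colors are not independent. Passing to a sparser subset of $K$ would cost an exponential factor. We avoid this loss by bounding the influence of any one center and then decoupling.

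\begin{rmk}\label{credit}
Cutting caps off a ball to make room for its neighbors is the idea behind Croft's planar construction \cite{croft}. The use of a random periodic set of centers, followed by a union bound over the copies of $K$, follows Conlon and Fox \cite{CF}.

We also recall a 2026 announcement, which we believe is due to Ilin, of an upper bound on $\chi(\R^n)$ with base roughly $2.605$. We have not been able to consult it, and its method may overlap with ours. Our base is smaller than that figure, but we do not claim priority for going below $3$ or $2^{3/2}$.
\end{rmk}

\subsection{Notation}\label{notation}

We write $f\ll g$, $g\gg f$ or $f=O(g)$ if $|f|\le Cg$ for an absolute constant $C$ and all large $n$. Throughout, $n$ is assumed to be large. The Euclidean norm is $\|\cdot\|$, and $B(x,t)$ is the open ball with center $x$ and radius $t$. We write $\vol$ for Lebesgue measure, $\omega_n$ for the volume of the unit ball, and
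\[\kappa:=\frac{3\sqrt3}{4},\]
so that our base is $2\kappa$.

We use the following standard facts about a Poisson process $P$ of constant intensity $\mu$ (see \cite[Chapters 3--5]{LP}).
\begin{itemize}
\item For Borel $\Omega$, the count $|P\cap\Omega|$ is a Poisson variable with mean $\mu\vol(\Omega)$.
\item Splitting $P$ by independent fair coins gives two independent Poisson processes of intensity $\mu/2$.
\item For Borel $h\ge0$, we have $\E\exp(\sum_{z\in P}h(z))=\exp(\mu\int(e^{h(z)}-1)\,dz)$.
\item For measurable $F\ge0$, we have $\E\sum_{c\in P}F(c,P\setminus\{c\})=\mu\int\E F(c,P)\,dc$ (the Mecke formula).
\end{itemize}

\section{Reductions}

Both theorems will follow from constructing one set which avoids distance $1$ and meets many copies of $K$. For the chromatic number, translates are enough.

\begin{lem}[Szlam \cite{szlam}]\label{szlam}
Suppose $S\subset\R^n$ has no two points at distance $1$ and meets every translate of a finite set $K$. Then $\chi(\R^n)\le|K|$. If $S$ is Borel, the color classes may be taken to be Borel.
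\end{lem}
\begin{proof}
Order $K$, and color $p\in\R^n$ by the first $x\in K$ with $p+x\in S$. The class of color $x$ lies in $S-x$, so it has no two points at distance $1$. It is Borel when $S$ is.
\end{proof}

For periodic sets, only finitely many copies need to be checked, provided that we meet them with some room to spare.

\begin{lem}\label{net}
Let $R\ge2$ and $L:=R+10$, and let $K\subset\R^n$ be a non-empty set of diameter at most $R$. There is a family $\FF$ of at most $\exp(O(n^2\log(nR)))$ congruent copies of $K$ with the following property. If $S\subset\R^n$ is $L\Z^n$-periodic, and every member of $\FF$ has a point $x$ with $B(x,1/n)\subset S$, then $S$ meets every congruent copy of $K$.

The same holds with translates in place of congruent copies, and then we may take $|\FF|\le\exp(O(n\log(nR)))$.
\end{lem}
\begin{proof}
We may assume $0\in K$. By periodicity, it is enough to meet the copies $UK+b$ with $U$ orthogonal and $b\in[0,L)^n$.

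Let $G$ be the set of points of $[0,L)^n$ whose coordinates are multiples of $1/(3n^{3/2})$. Then $|G|\le(3n^{3/2}L+1)^n$, and every $b$ is within $1/(3n)$ of some $b'\in G$.

Put $\epsilon:=1/(3nR)$, and let $H$ be a maximal set of orthogonal matrices which is $\epsilon$-separated in operator norm. Comparing volumes in the $n^2$-dimensional space of matrices gives $|H|\le(1+2/\epsilon)^{n^2}$. By maximality, every $U$ is within $\epsilon$ of some $U'\in H$.

For such $U',b'$ and every $x\in K$, we have
\[\|(Ux+b)-(U'x+b')\|\le\epsilon R+\frac1{3n}<\frac1n.\]
So $\FF:=\{U'K+b':U'\in H,\ b'\in G\}$ works. For translates, take $\FF:=\{K+b':b'\in G\}$.
\end{proof}

Next we explain how any set of centers gives a set avoiding distance $1$. Let $P\subset\R^n$ be locally finite. For $c\in P$, define the \textit{trimmed ball}
\[Q_c:=\left\{x\in B(c,1/2):\ \left\langle x-c,\frac{z-c}{\|z-c\|}\right\rangle<\frac{\|z-c\|-1}{2}\ \text{ for all }z\in P\setminus\{c\}\right\},\]
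and put $S(P):=\bigcup_{c\in P}Q_c$. The constraints with $\|z-c\|\ge2$ hold automatically, so each $Q_c$ is open.

\begin{lem}\label{trim}
Points of trimmed balls with different centers are at distance greater than $1$. Hence $S(P)$ has no two points at distance $1$.
\end{lem}
\begin{proof}
Let $x\in Q_c$ and $y\in Q_z$ with $z\ne c$. Write $z-c=\rho v$ with $\rho>0$ and $\|v\|=1$. Then
\[\|y-x\|\ge\langle y-x,v\rangle=\rho-\langle x-c,v\rangle-\langle y-z,-v\rangle>\rho-2\cdot\frac{\rho-1}{2}=1.\]
Two points of the same trimmed ball are at distance less than $1$, since they lie in an open ball of radius $1/2$.
\end{proof}

Our last preparation is a lower tail bound for the deletion method. One should read $z\to c$ as saying that $z$ spoils the candidate $c$.

\begin{lem}\label{survivor}
Let $P$ be a Poisson process on $\R^n$ of intensity $\mu$, and let $\Omega\subset\R^n$ be Borel with $\lambda:=\mu\vol(\Omega)<\infty$. Let $\to$ be a Borel relation between points $z\in\R^n$ and $c\in\Omega$ such that
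\begin{itemize}
\item[(a)] $\mu\vol\{z\in\R^n:z\to c\}\le1/100$ for every $c\in\Omega$;
\item[(b)] $\mu\vol\{c\in\Omega:z\to c\}\le1$ for every $z\in\R^n$.
\end{itemize}
Then, with probability at least $1-8\exp(-\lambda/30)$, there is some $c\in P\cap\Omega$ such that no $z\in P\setminus\{c\}$ satisfies $z\to c$.
\end{lem}
\begin{proof}
Let $X:=|P\cap\Omega|$. The Chernoff bound gives $\P(X\le\lambda/2)\le\exp(-\lambda/8)$. Let $\mathcal B$ be the event that $X>\lambda/2$ and the conclusion fails. It suffices to show that $\P(\mathcal B)\le7\exp(-\lambda/30)$.

Split $P=P_1\cup P_2$ by independent fair coins, and set
\[Y:=\#\{c\in P_1\cap\Omega:\ z\to c\text{ for some }z\in P_2\}.\]
Condition on an outcome of $P$ in $\mathcal B$. Each $c\in P\cap\Omega$ has some $z\in P\setminus\{c\}$ with $z\to c$, and with probability $1/4$ we have both $c\in P_1$ and $z\in P_2$. Thus the conditional mean of $Y$ is at least $X/4$. Since $Y\le X$, the conditional probability that $Y\ge X/8$ is at least $1/7$. Therefore
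\begin{equation}\label{decouple}
\P(\mathcal B)\le7\,\P(Y\ge\lambda/16).
\end{equation}

We now drop the conditioning, so that $P_1$ and $P_2$ are independent Poisson processes of intensity $\mu/2$. Write $a(z):=\mu\vol\{c\in\Omega:z\to c\}$. Given $P_2$, the variable $Y$ is Poisson with mean at most $\frac12\sum_{z\in P_2}a(z)$. A Poisson variable $Z$ with mean $m$ satisfies $\E\,2^Z=e^m$. Hence
\[\E\,2^Y\le\E\exp\left(\frac12\sum_{z\in P_2}a(z)\right)=\exp\left(\frac\mu2\int\left(e^{a(z)/2}-1\right)dz\right).\]
By (b), we have $e^{a(z)/2}-1\le a(z)$. By (a) and Fubini's theorem, $\mu\int a(z)\,dz\le\lambda/100$. So $\E\,2^Y\le\exp(\lambda/200)$, and Markov's inequality gives
\[\P(Y\ge\lambda/16)\le\exp\left(\frac{\lambda}{200}-\frac{\lambda\ln2}{16}\right)\le\exp(-\lambda/30).\]
Together with Eq.~\ref{decouple}, this completes the proof.
\end{proof}

\section{The construction}

For comparison, we first sketch how random centers recover the base $3$. Let $P$ be a Poisson process of intensity $\mu$. Keep a point $x$ if it lies within $1/2$ of one center and is at distance more than $3/2$ from all the others. The points we keep avoid distance $1$, and their expected density is
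\[\mu(1/2)^n\omega_n\cdot\exp\left(-\mu(3/2)^n\omega_n\right).\]
The best choice of $\mu$ makes this $3^{-n}/e$.

With trimmed balls, the centers that can remove $x$ from $Q_c$ no longer fill a ball of radius $3/2$. When $x$ is on the boundary of $B(c,1/2)$, they fill the solid cardioid $\rho\le1+\cos\theta$, in polar coordinates about $c$ with axis through $x$. In high dimensions, the volume of this body is governed by its greatest distance from the axis, which is
\[\max_\theta\,(1+\cos\theta)\sin\theta=\frac32\cdot\sqrt{\frac34}=\kappa.\]
The maximum occurs at $\theta=60^\circ$, the angle which appears in \cite{hunter}.

We now make this precise, leaving the margin required by Lemma~\ref{net}. Set
\[\eta:=\frac1n,\qquad r:=\frac12-\eta,\qquad V:=\vol(B(0,r))=r^n\omega_n.\]
Note that $2^{-n}\omega_n\ll V\le2^{-n}\omega_n$.

\begin{defn}
Suppose $\|x-c\|<r$. We say that $z\in\R^n$ \textit{blocks} the pair $(x,c)$ if
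\begin{equation}\label{block}
\|z-x\|^2-\|x-c\|^2\le(1+2\eta)\|z-c\|.
\end{equation}
Given a locally finite set $P$, a point $x$ is \textit{safe} if there is some $c\in P\cap B(x,r)$ such that no $z\in P\setminus\{c\}$ blocks $(x,c)$.
\end{defn}

If $z=c+\rho v$ with $\rho>0$ and $\|v\|=1$, then expanding the square shows that Eq.~\ref{block} is equivalent to
\begin{equation}\label{cardioid}
\rho\le1+2\eta+2\langle x-c,v\rangle.
\end{equation}
We record two consequences. First, if $z$ blocks $(x,c)$, then $\|z-c\|<2$. So whether $x$ is safe depends only on $P\cap B(x,5/2)$.

Second, suppose that $c$ witnesses that $x$ is safe. Then every $z=c+\rho v\in P\setminus\{c\}$ satisfies $\langle x-c,v\rangle<(\rho-1)/2-\eta$. Since also $\|x-c\|<1/2-\eta$, we obtain
\begin{equation}\label{safe ball}
B(x,\eta)\subset Q_c\subset S(P).
\end{equation}

We need two volume estimates, whose proofs are postponed to Subsection~\ref{computation}. The first bounds the set of centers which block a given pair. The second bounds the influence of a given center.

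\begin{prp}\label{volumes}
There is an absolute constant $C_0\ge1$ such that the following hold.
\begin{itemize}
\item[(i)] Whenever $\|x-c\|<r$, we have
\[\vol\{z:z\text{ blocks }(x,c)\}\le C_0\kappa^n\omega_n.\]
\item[(ii)] For every $1$-separated set $K$ and every $z\in\R^n$, we have
\[\sum_{x\in K}\vol\{c\in B(x,r):z\text{ blocks }(x,c)\}\le36\,C_0\,(13/4)^{n/2}\kappa^nV.\]
\end{itemize}
\end{prp}

From now on, fix
\[\mu:=\frac{1}{100\,C_0\kappa^n\omega_n},\qquad\text{so that}\qquad\mu V\gg(2\kappa)^{-n}.\]
Given $L\ge10$, let $P_L$ be the random periodic set $P_0+L\Z^n$, where $P_0$ is a Poisson process of intensity $\mu$ on $[0,L)^n$. An open set of diameter less than $L$ maps injectively to $\R^n/L\Z^n$. So the restriction of $P_L$ to such a set is an ordinary Poisson process of intensity $\mu$.

\begin{prp}\label{hitting}
There is an absolute constant $\gamma>0$ such that the following holds. Let $K$ be $1$-separated with diameter at most $R$, and let $L:=R+10$. Then
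\[\P(\text{no point of }K\text{ is safe for }P_L)\le8\exp\left(-\gamma|K|(2\kappa)^{-n}\right).\]
\end{prp}
\begin{proof}
The event depends only on the centers in $\bigcup_{x\in K}B(x,5/2)$, a set of diameter at most $R+5<L$. We may therefore replace $P_L$ by a Poisson process $P$ of intensity $\mu$ on $\R^n$.

Let $\Omega:=\bigcup_{x\in K}B(x,r)$. These balls are disjoint, because $r<1/2$. So
\[\lambda:=\mu\vol(\Omega)=|K|\mu V\gg|K|(2\kappa)^{-n},\]
and each $c\in\Omega$ lies in $B(x_c,r)$ for a unique $x_c\in K$. Declare that $z\to c$ if $z$ blocks $(x_c,c)$.

Condition (a) of Lemma~\ref{survivor} holds by Proposition~\ref{volumes}(i) and our choice of $\mu$. For condition (b), Proposition~\ref{volumes}(ii) gives
\[\mu\vol\{c\in\Omega:z\to c\}\le\frac{36}{100}\left(\frac{13}{4}\right)^{n/2}r^n\le\left(\frac{13}{16}\right)^{n/2}\le1.\]
Hence, with probability at least $1-8\exp(-\lambda/30)$, there is some $c\in P\cap\Omega$ such that no other center blocks $(x_c,c)$. In that case $x_c$ is safe.
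\end{proof}

Both theorems now follow quickly.

\begin{proof}[Proof of Theorem~\ref{ramsey}]
Let $L:=R+10$, and let $\FF$ be the family of congruent copies of $K$ given by Lemma~\ref{net}. Each of them is $1$-separated with diameter at most $R$. By Proposition~\ref{hitting}, the probability that some member of $\FF$ has no safe point for $P_L$ is at most
\[8\exp\left(O(n^2\log(nR))-\gamma Cn^2\log(nR)\right).\]
This is less than $1$ if $C$ is large enough. Fix an outcome in which every member of $\FF$ has a safe point.

Color the $L\Z^n$-periodic set $S(P_L)$ red, and its complement blue. By Lemma~\ref{trim}, no two red points are at distance $1$. By Eq.~\ref{safe ball} and Lemma~\ref{net}, every congruent copy of $K$ contains a red point.

For the last assertion, take $K=\ell_m$ and $R=m$, where $m:=\lceil2Cn^3(2\kappa)^n\rceil$. Since $2\kappa<e$, we have $\log(nm)\le2n$ for large $n$, so the hypothesis on $|K|$ holds.
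\end{proof}

\begin{proof}[Proof of Theorem~\ref{chromatic}]
Let $C'$ be a large absolute constant. As $2\kappa<3$, for large $n$ we can choose $K\subset\{0,1,2\}^n$ with
\[|K|=\lceil C'n\log n\,(2\kappa)^n\rceil.\]
This set is $1$-separated, with diameter at most $R:=2\sqrt n$. Put $L:=R+10$.

Lemma~\ref{net} provides a family of $\exp(O(n\log n))$ translates of $K$. By Proposition~\ref{hitting} and a union bound, there is an outcome of $P_L$ for which each of them has a safe point. Then $S(P_L)$ is an open set which avoids distance $1$ and meets every translate of $K$. Lemma~\ref{szlam} gives the required coloring.

For the density statement, fix $x\in\R^n$. At most one center can witness that $x$ is safe, by Eq.~\ref{safe ball} and Lemma~\ref{trim}. So the Mecke formula and Proposition~\ref{volumes}(i) give
\[\P(x\text{ is safe})=\mu\int_{B(x,r)}\exp\left(-\mu\vol\{z:z\text{ blocks }(x,c)\}\right)dc\ge e^{-1/100}\mu V.\]
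Averaging over $x\in[0,L)^n$, we see that some outcome of $S(P_L)$ has density at least $e^{-1/100}\mu V\gg(2\kappa)^{-n}$.
\end{proof}

\subsection{The computation}\label{computation}

It remains to prove Proposition~\ref{volumes}. As in \cite{hunter}, we start from the distribution of an inner product. If $u$ is a fixed unit vector and $v$ is a uniformly random one, then $s:=\langle u,v\rangle$ has density
\begin{equation}\label{pdf}
b_n(1-s^2)^{(n-3)/2}\quad\text{on }(-1,1),\qquad\text{where}\quad b_n=\frac{\Gamma(n/2)}{\sqrt\pi\,\Gamma((n-1)/2)}.
\end{equation}
By Stirling's formula, $\sqrt n\ll b_n\ll\sqrt n$.

\begin{proof}[Proof of Proposition~\ref{volumes}(i)]
Write $x-c=\|x-c\|u$ with $u$ a unit vector. Let $v$ and $s$ be as above, and put $s_+:=\max(s,0)$. Since $2\|x-c\|<1$, we have
\[0<1+2\eta+2\langle x-c,v\rangle\le(1+2\eta)(1+s_+).\]
Integrating Eq.~\ref{cardioid} in polar coordinates about $c$, and using $(1+2\eta)^n\le e^2$, gives
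\[\vol\{z:z\text{ blocks }(x,c)\}=\omega_n\,\E\left(1+2\eta+2\langle x-c,v\rangle\right)^n\le e^2\omega_n\,\E(1+s_+)^n.\]

Let $g(s):=(1+s)^{3/2}(1-s)^{1/2}$. Then $g(1/2)=\kappa$ and $g'(1/2)=0$. Also, on $[0,1)$ we have
\[(\log g)''(s)=-\frac{3}{2(1+s)^2}-\frac{1}{2(1-s)^2}\le-\frac12.\]
Hence $g(s)\le\kappa\exp(-(s-1/2)^2/4)$ on this interval. By Eq.~\ref{pdf},
\begin{align*}
\E(1+s_+)^n&\le1+b_n\int_0^1(1+s)^3g(s)^{n-3}\,ds\\
&\le1+8b_n\kappa^{n-3}\int_{\R}\exp\left(-\frac{(n-3)t^2}{4}\right)dt\ll\kappa^n.\qedhere
\end{align*}
\end{proof}

For part (ii), we must count the points of $K$ near $z$. The usual volume bound $(2t+1)^n$ for a ball of radius $t$ is too weak here, so we use a crude form of Blichfeldt's argument \cite{blichfeldt}.

\begin{lem}\label{count}
If $K$ is $1$-separated, then for all $z\in\R^n$ and $t\ge0$,
\[\#\{x\in K:\|x-z\|\le t\}\le18\,(13/4)^{n/2}(1+t^n).\]
\end{lem}
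\begin{proof}
Suppose that $m\ge1$ distinct points $x_1,\dots,x_m\in K$ lie within $2/3$ of a point $y$. Then
\[m(m-1)\le\sum_{i,j}\|x_i-x_j\|^2\le2m\sum_i\|x_i-y\|^2\le\frac89m^2,\]
so $m\le9$. Thus the balls $B(x,2/3)$ with $x\in K$ cover each point at most $9$ times.

Now suppose $\|x-z\|\le t$. The points $y\in B(x,2/3)$ with $\langle y-x,x-z\rangle\le0$ make up at least half of that ball, and they satisfy $\|y-z\|^2\le t^2+4/9$. Comparing volumes, the number of such $x\in K$ is at most
\[18\,\frac{(t^2+4/9)^{n/2}}{(2/3)^n}=18\left(1+\frac{9t^2}{4}\right)^{n/2}\le18\left(\frac{13}{4}\right)^{n/2}\max(1,t)^n.\qedhere\]
\end{proof}

Blocking is invariant under isometries. So we can define a function $w:[0,\infty)\to[0,V]$ by
\[w(\|z-x\|):=\vol\{c\in B(x,r):z\text{ blocks }(x,c)\}.\]
It vanishes on $[5/2,\infty)$.

\begin{lem}\label{monotone}
The function $w$ is non-increasing.
\end{lem}
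\begin{proof}
Take $x=0$, and fix $c\in B(0,r)$ and a unit vector $v$. It suffices to show that the set of $t\ge0$ for which $tv$ blocks $(0,c)$ is an interval containing $0$.

For $t\le\|c\|$, the left side of Eq.~\ref{block} is non-positive, so $tv$ blocks. For $t>\|c\|$, the condition reads $\phi(t)\le1+2\eta$, where
\[\phi(t):=\frac{t^2-\|c\|^2}{\|tv-c\|}.\]
The function $t\mapsto\|tv-c\|$ is $1$-Lipschitz and is at least $t-\|c\|$. Therefore
\[(\log\phi)'(t)\ge\frac{2t}{t^2-\|c\|^2}-\frac{1}{t-\|c\|}=\frac{1}{t+\|c\|}>0.\]
So $\phi$ is increasing, which proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{volumes}(ii)]
For $0<h<V$, let $t_h:=\sup\{t\ge0:w(t)>h\}$; this is well-defined as $w(0)=V$. By Lemma~\ref{monotone}, the set $\{y\in\R^n:w(\|y\|)>h\}$ is a ball of radius $t_h$, up to its boundary. So Fubini's theorem and part (i) give
\[\omega_n\int_0^Vt_h^n\,dh=\int_{\R^n}w(\|y\|)\,dy=\int_{B(0,r)}\vol\{y:y\text{ blocks }(0,c)\}\,dc\le C_0\kappa^n\omega_nV.\]
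Combining this with Lemma~\ref{count}, we conclude that
\begin{align*}
\sum_{x\in K}w(\|z-x\|)&\le\int_0^V\#\{x\in K:\|x-z\|\le t_h\}\,dh\\
&\le18\,(13/4)^{n/2}\left(V+C_0\kappa^nV\right)\le36\,C_0\,(13/4)^{n/2}\kappa^nV.\qedhere
\end{align*}
\end{proof}

\section{Conclusion}

One might hope to lower the base by separating neighboring balls more cleverly. We show that our cut is already optimal for each pair of balls. This also justifies the formula for its cost given in the introduction.

Write $B:=B(0,1/2)$. For $1\le\rho\le2$, let
\[p(\rho):=\P_{x\sim B}(x+u\in B),\qquad\text{where }\|u\|=\rho-1.\]

\begin{prp}\label{limit}
Let $1\le\|z\|\le2$. Suppose that $A\subset B$ and $A'\subset B+z$ are measurable, and that no point of $A$ is at distance exactly $1$ from a point of $A'$. Then
\[\vol(B\setminus A)+\vol((B+z)\setminus A')\ge p(\|z\|)\vol(B),\]
with equality for the two trimmed balls of $P=\{0,z\}$. Furthermore,
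\[\int_{1\le\|z\|\le2}p(\|z\|)\,dz\gg n^{-1/2}\kappa^n\omega_n.\]
\end{prp}
\begin{proof}
Let $v:=z/\|z\|$ and $u:=z-v$. The lens $B\cap(B+u)$ has volume $p(\|z\|)\vol(B)$. For every $x$ in this lens we have $x+v\in B+z$, and either $x\notin A$ or $x+v\notin A'$. This proves the inequality. The hyperplane $\langle x,v\rangle=\|u\|/2$ cuts the lens into two caps, which are congruent to the two caps removed by trimming. This gives the case of equality.

For the integral, we use the argument of \cite{hunter}. If $x\in B$ and $\|u\|=1/2$, and the angle between $x$ and $u$ is at least $120^\circ$, then
\[\|x+u\|^2\le\|x\|^2-\|x\|\|u\|+\|u\|^2\le\frac14.\]
So Eq.~\ref{pdf} gives
\[p(3/2)\ge b_n\int_{1/2}^{1/2+1/n}(1-s^2)^{(n-3)/2}\,ds\gg n^{-1/2}(3/4)^{n/2}.\]
The caps shrink as $\rho$ grows, so $p$ is non-increasing. Hence the integral is at least $p(3/2)\left((3/2)^n-1\right)\omega_n\gg n^{-1/2}\kappa^n\omega_n$.
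\end{proof}

Thus, for Poisson centers, the expected sum of the pairwise losses at one ball exceeds the volume of that ball once the intensity is a large multiple of $\sqrt n/(\kappa^n\omega_n)$. An argument which places balls of diameter $1$ at Poisson centers, and simply adds up these losses, cannot beat the base $3\sqrt3/2$.

\subsection{Final thoughts}

We have not determined the growth rate of $\chi(\R^n)$, and the gap between the bases $1.239$ and $2.599$ remains wide. Our sets consist of pieces of diameter at most $1$ lying at distance at least $1$ from each other. By the Brunn--Minkowski and isodiametric inequalities, such sets have density at most $2^{-n}$ (cf.\ \cite{KMOR}). It would be interesting to find the best base for sets of this kind, which we now know lies between $2$ and $3\sqrt3/2$.

At the intensity we use, a center has about $(2/\sqrt3)^n$ neighbors at distance close to $3/2$, and these account for almost all of the trimming. A natural route to further progress is to find a set of centers, of the same density, with exponentially fewer such neighbors and no compensating excess at other distances. This resembles the problem of beating the Minkowski--Hlawka bound for sphere packings by an exponential factor, although we know of no formal reduction between the two.

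\end{document}
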